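# Symmetric conformal boundary conditions for anomaly-free chiral fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that free massless fermions on a half-line admit a simple conformal boundary condition of finite index preserving a compact connected symmetry group if and only if the levels of the incoming and outgoing currents agree. No conformal embedding is assumed and no spectator fields are added. The boundary condition is obtained, with the help of the index theory of subfactors, as an infrared limit of the ground state of a quantum rotor coupled to the fermions.

## 1 Introduction

A two-dimensional conformal field theory is put on a half-plane by a rule that turns incoming waves into outgoing ones. The rule is conformal if no energy crosses the boundary [1], and it preserves a continuous symmetry if no charge does. The second requirement cannot be met when the symmetry has a 't Hooft anomaly [2, 3]. It has long been expected that, conversely, a non-anomalous symmetry is preserved by some simple conformal boundary condition. For finite symmetries this fails in general [4]. For connected groups the question has been open even for free fermions, which describe the lowest partial waves scattered by a magnetic monopole [5].

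In that setting a compact connected Lie group $G$ acts on $N$ incoming and $N$ outgoing Majorana fermions through homomorphisms $\iota_+,\iota_-:G\to SO(N)$. The anomaly cancels when

$$\operatorname{tr}(\iota_+X\,\iota_+Y)=\operatorname{tr}(\iota_-X\,\iota_-Y)\qquad\text{for all }X,Y\in\mathfrak g .\tag{1.1}$$

Unless the two representations are equivalent, no linear reflection is symmetric. Boundary states for abelian $G$ were constructed in [6, 7]. The case where the current algebra of $G$ is conformally embedded was solved in [8], and the generic case was left there as an open problem. In [9], embeddings related by an automorphism, and embeddings whose cosets share a conformal subalgebra, were treated as well; see also [10]. The general construction proposed in [9] adds and then gaps spectator fields, and it rests on a conjectured orbifold equivalence of the two cosets. In particular, no unconditional solution was known for the 1-5-7-8-9 model.

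In the present paper we show that (1.1) is always sufficient. Boundary conditions are understood in the operator sense, as in [11], and are defined in Sec. 2. In Sec. 3 we couple the fermions to a $G$-valued rotor. The idea goes back to Polchinski [12], and non-abelian rotors are studied in [13]. That such an impurity should flow to a conformal boundary condition is the hypothesis of Affleck and Ludwig [14]. We prove this for a suitable ground state without solving the model.

Sec. 4 shows that the ground state defines a subfactor of finite index. Sec. 5 shows that the index bound survives an infrared limit, taken by compactness as in [15]. Sec. 6 deduces the gluing of the currents and of the stress tensor. Auxiliary facts are proved in the appendices.

## 2 Gluing conditions

**Free fermions.** Let $\mathcal H$ be the Fock space of $N$ chiral Majorana fields

$$\psi^j(u)=\frac1{\sqrt{2\pi}}\int_0^\infty\big(a_j(p)e^{-ipu}+a_j^*(p)e^{ipu}\big)\,dp,$$

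with vacuum $\Omega_0$ and energy $P$. The smeared fields satisfy $\|\psi(f)\|\le\|f\|_2$. The unitary $e^{itP}$ implements $f\mapsto f_t=f(\cdot-t)$, and $D_\lambda$ implements $f\mapsto f^\lambda=\lambda^{-1/2}f(\cdot/\lambda)$. The stress tensor and the currents are

$$T(f)=\tfrac i2\int f:\!\psi\cdot\psi'\!:,\qquad J(\xi)=-\tfrac i2\int :\!\psi\cdot\xi\psi\!:,\qquad \xi\in C_c^\infty(\mathbb R,\mathfrak{so}(N)).\tag{2.1}$$

Let $\mathcal A(I)$ be the von Neumann algebra generated by the fields supported in $I$. On a graded Hilbert space with parity $\Gamma$, put $Z=(1+i\Gamma)/(1+i)$ and write $\mathcal M^\natural=Z\mathcal M'Z^*$ for the graded commutant. We use the following standard facts [16–19].

**(F1)** For an interval or half-line $I$, the algebra $\mathcal A(I)$ and its even part are type III factors. The vector $\Omega_0$ is cyclic and separating for $\mathcal A(I)$, and the modular group is the Möbius flow preserving $I$. The algebra $\mathcal A(I)^\natural$ is generated by the fields supported outside $I$. Removing a point from $I$ does not change $\mathcal A(I)$.

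**(F2)** Diffeomorphisms and loops in $Spin(N)$ supported in $I$ are implemented by even unitaries in $\mathcal A(I)$. The implementers $U(\gamma)$ of loops form a central extension of the loop group, with generators $J(\xi)$ and Lie algebra cocycle proportional to $\int\operatorname{tr}(\xi\eta')$. Smooth families of implementers preserve the domain of $P^{1/2}$ and are differentiable on it.

**(F3)** One has $J(\xi)^2\le C_\xi(P+1)$, uniformly on compact families. The forms $P_A=P-J(A)-\frac1{8\pi}\int\operatorname{tr}A^2$ satisfy

$$U(\gamma)^*P_AU(\gamma)=P_{\gamma^{-1}A\gamma+\gamma^{-1}\gamma'}.\tag{2.2}$$

**Boundary conditions.** A *half-line theory* consists of a graded Hilbert space $\mathcal K$, an even unit vector $\Omega$, an even operator $H\ge0$ with $H\Omega=0$, and two representations $\psi_\pm$ of the anticommutation relations by odd operators, such that:

**(B1)** $e^{itH}\psi_\pm(f)e^{-itH}=\psi_\pm(f_t)$, and $\Omega$ is cyclic for the two fields together.

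**(B2)** $\psi_-(f)$ anticommutes with $\psi_+(g)$ whenever $\operatorname{supp}f$ lies to the left of $\operatorname{supp}g$.

The incoming and outgoing fields at time $t$ and distance $x>0$ from the boundary are $\psi_+(t+x)$ and $\psi_-(t-x)$. Condition (B2) is their locality on the half-plane.

The annihilation parts of $\psi_\pm$ lower the energy, so they kill $\Omega$. Hence there are isometries $V_\pm:\mathcal H\to\mathcal K$ intertwining $\psi$ with $\psi_\pm$ and sending $\Omega_0$ to $\Omega$. Let $\mathcal A_\pm(I)$ be generated by $\psi_\pm$ in $I$, and put $\mathcal M(I)=\mathcal A_+(I)\vee\mathcal A_-(I)$. For bounded $I$, the vector $\Omega$ is cyclic and separating for $\mathcal M(I)$ by Proposition B.1. Thus $V_\pm$ identifies $\mathcal A_\pm(I)$ with $\mathcal A(I)$.

Formulas (2.1) define forms $T_\pm$ and $J_\pm$ on $\mathcal D=\bigcap_nD(H^n)$, by Proposition C.1. We call a half-line theory a *simple conformal boundary condition of finite index* if:

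**(B3)** $T_+=T_-$.

**(B4)** For bounded $I$, the maps $x\mapsto V_\pm^*xV_\pm$ send $\mathcal M(I)$ into $\mathcal A(I)$. The resulting conditional expectations $E_\pm:\mathcal M(I)\to\mathcal A_\pm(I)$ satisfy $x\le d\,E_\pm(x)$ for $x\ge0$, with $d<\infty$ independent of $I$.

**(B5)** $\ker H=\mathbb C\Omega$.

It is *$G$-symmetric* if:

**(B6)** $J_+(f\,\iota_+X)=J_-(f\,\iota_-X)$ for all $X\in\mathfrak g$ and $f\in C_c^\infty(\mathbb R)$.

The contraction $W=V_-^*V_+$ is the boundary state, written as a map from the incoming to the outgoing Fock space. Conditions (B3) and (B6) say that it intertwines the stress tensors and the $G$-currents. Condition (B4) is the operator form of the finiteness of the boundary entropy.

The number $\|J(fX)\Omega_0\|^2$ is proportional to $\operatorname{tr}X^2$, so (B6) implies (1.1).

**Summarizing:** assuming (1.1), we have to construct a theory satisfying (B1)–(B6). These conditions involve only $\mathfrak g$. We may therefore pass to a finite cover and suppose that $G$ is the product of a torus and a simply connected group, and that $\iota_\pm$ lift to $Spin(N)$.

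## 3 Rotor model

### 3.1 Hilbert space

Let $\mathcal L$ be the group of smooth maps $\gamma:\mathbb R\to G$ that equal $1$ outside $[-5,5]$ and are constant on $[-\frac12,\frac12]$. Let $\tilde{\mathcal L}$ be its central extension by the implementers of $\iota_+\gamma$. Let $\tilde{\mathcal L}_0$ be the subgroup defined by $\gamma(0)=1$, so that $\tilde{\mathcal L}/\tilde{\mathcal L}_0=G$. For functions that are trivial near $0$, write $\iota$ for the map that applies $\iota_+$ on $u>0$ and $\iota_-$ on $u<0$.

We claim that $\tilde{\mathcal L}_0$ has a representation $\varrho$ on $\mathcal H$ by implementers of $\iota\gamma$, with generators $J(\iota\xi)$ and with the central circle acting by scalar multiplication. Loops supported on opposite sides of $0$ commute in $\tilde{\mathcal L}_0$, and on the right side $\varrho$ is tautological. On the left side we must identify the two central extensions defined by $\iota_+$ and $\iota_-$.

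By (1.1) and (F2), the map $J(\iota_+\xi)\mapsto J(\iota_-\xi)$ identifies their Lie algebras. Since $\pi_2(G)=0$, the identity component of the loop group is simply connected, and the identification integrates over it [17, Ch. 4].

The group of components is $\pi_1(G)\cong\mathbb Z^r$. Represent a basis by loops in the central torus with disjoint supports. Their lifts commute in both extensions. By (1.1) and (2.2), they act on the two Lie algebras in the same way. The identification therefore extends to all components, which proves the claim.

Consider the functions $\Psi:\tilde{\mathcal L}\to\mathcal H$ with

$$\Psi(\gamma\ell)=\varrho(\ell)^{-1}\Psi(\gamma)\qquad\text{for }\ell\in\tilde{\mathcal L}_0 .$$

Triangulate $G$ so finely that each top simplex $\Sigma_\alpha$ has a neighbourhood with a smooth section $\sigma_\alpha$ of $\tilde{\mathcal L}\to G$, whose values are supported in $(-1,1)$. Put $\Psi_\alpha=\Psi\circ\sigma_\alpha$. The restrictions of the $\Psi_\alpha$ to the $\Sigma_\alpha$ identify the square-integrable $\Psi$ with

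$$\mathcal H\otimes K,\qquad K=L^2(G).$$

The group $\tilde{\mathcal L}$ acts by $(\Lambda(\beta)\Psi)(\gamma)=\Psi(\beta^{-1}\gamma)$. We write $\Lambda(\exp s\xi)=e^{isQ(\xi)}$, where $\xi$ is lifted by the generator $J(\iota_+\xi)$. If $\beta$ is supported in an interval $I\supset(-1,1)$, then $\Lambda(\beta)$ is an even element of $\mathcal A(I)\otimes B(K)$.

### 3.2 Hamiltonian

For $\gamma\in\mathcal L$ put $A(\gamma)=\iota(\gamma^{-1}\gamma')$. By (2.2), the number $\langle\Psi(\gamma),P_{A(\gamma)}\Psi(\gamma)\rangle$ depends only on $h=\gamma(0)$.

Choose a function $\chi$ supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Choose also a basis $X_a$ of $\mathfrak g$, orthonormal for an invariant scalar product. Define

$$q(\Psi)=\int_G\langle\Psi(\gamma),P_{A(\gamma)}\Psi(\gamma)\rangle\,dh+\sum_a\|Q(\chi X_a)\Psi\|^2.\tag{3.1}$$

The second term is the kinetic energy of the rotor. By (F3), the first term is equivalent to $P$ up to constants. Thus $q$ is a sum of closed semibounded forms.

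Write $\exp(-s\xi)\sigma_\alpha(h)=\sigma_\alpha(e^{-s\xi(0)}h)\,\ell(s,h)$ with $\ell(s,h)\in\tilde{\mathcal L}_0$. Differentiating with (F2) gives

$$(iQ(\xi)\Psi)_\alpha=-\partial_{\xi(0)}\Psi_\alpha+i\big(J(\zeta)+c\big)\Psi_\alpha.\tag{3.2}$$

Here $\partial_X$ is the right-invariant vector field, and $\zeta$ and $c$ are smooth in $h$ and linear in $\xi$. The formula holds for smooth $\Psi$ with values in $D(P^{1/2})$, and hence in the sense of distributions.

By (F3), the last term in (3.2) is controlled by $(P+1)^{1/2}\Psi_\alpha$. So the domain of $q$ consists of the $\Psi$ for which $P^{1/2}\Psi_\alpha$ and $d\Psi_\alpha$ are locally square-integrable in every chart. It is dense. Let $\mathsf H$ be the even self-adjoint operator defined by $q$, shifted so that its spectrum starts at $0$. Put $\tau_t=\operatorname{Ad}e^{it\mathsf H}$.

Let $R$ be the direct sum of the Neumann Laplacians of the simplices. It has compact resolvent. The same estimates give

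$$P+R\le C(\mathsf H+1),\qquad Q(\xi)^2\le C_\xi(\mathsf H+1).\tag{3.3}$$

If $f$ is supported outside $[-1,1]$, then $\psi(f)$ commutes with all terms of (3.1) except $P$, and it preserves the form domain. Hence $[\mathsf H,\psi(f)]=i\psi(f')$. Integration gives

$$\tau_t(\psi(f))=\psi(f_t)\quad\text{if }\operatorname{supp}f_s\text{ avoids }[-1,1]\text{ for all }s\text{ between }0\text{ and }t.\tag{3.4}$$

### 3.3 Charge conservation

Let $\phi$ be supported in $(-4,4)$ and equal to $1$ on $[-3,3]$. Fix $X\in\mathfrak g$ and put $Q=Q(\phi X)$ and $\beta=\exp(s\phi X)$.

The loop $\beta$ is constant on $[-1,1]$. Conjugation by $\Lambda(\beta)$ therefore only rotates the basis $X_a$ in (3.1), and this does not change the kinetic term. For $\gamma$ supported in $(-1,1)$ we have $A(\beta\gamma)=A(\gamma)+s\phi'\iota X$, where the two summands have disjoint supports. Hence

$$e^{-isQ}\,\mathsf H\,e^{isQ}=\mathsf H-sJ(\phi'\iota X)+cs^2 .$$

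The current is infinitesimally $\mathsf H$-bounded by (3.3) and (F3). We apply Trotter's formula to $e^{i(\mathsf H-sJ)}e^{-i\mathsf H}$, using (3.4) and the Weyl relations of this abelian current. The result is

$$\tau_1(e^{isQ})=e^{i\theta s^2}\,e^{isQ}\,e^{isJ(g_+\iota_+X)}\,e^{isJ(g_-\iota_-X)},\qquad \int g_\pm=\pm1,\tag{3.5}$$

where $\theta$ is a constant and $g_\pm$ are the parts of $\phi(\cdot-1)-\phi$ supported in $\pm u>1$. We have obtained

**Proposition 3.1.** *If (1.1) holds, there is an even Hamiltonian $\mathsf H$ on $\mathcal H\otimes K$, with spectrum starting at $0$, that satisfies (3.3), (3.4) and (3.5).*

## 4 Ground state

### 4.1 Incoming and outgoing fields

For compactly supported $f$, define $\psi_\pm(f)=\tau_{-t}(\psi(f_t))$ with $\pm t$ large. By (3.4), these are translation covariant representations of the anticommutation relations, and $\psi_\pm=\psi$ on $\pm u>1$. Let $\mathcal A_\pm(I)$ be the algebras they generate. For $r-l\ge2$ put

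$$\mathcal F(l,r)=\big(\mathcal A_-(-\infty,l)\vee\mathcal A_+(r,\infty)\big)^\natural .$$

Then $\tau_t\mathcal F(l,r)=\mathcal F(l+t,r+t)$. By (F1), $\mathcal F(l,r)=\mathcal A(l,r)\otimes B(K)$ for $l\le-1$ and $r\ge1$.

The fields $\psi_-(f)$ and $\psi_+(g)$ anticommute when $\operatorname{supp}f+2$ lies to the left of $\operatorname{supp}g$. Consequently

$$\mathcal A_-(l,r)\subset\mathcal F(l,r+2),\qquad\mathcal A_+(l,r)\subset\mathcal F(l-2,r).\tag{4.1}$$

Let $y_n$ be a bounded sequence in a fixed $\mathcal F(l,r)$ that tends strongly to $0$. By (3.3) and Proposition A.1, $\|y_n1_{[0,E]}(\mathsf H)\|\to0$ for each $E$. It follows that

$$y_n^*y_n\le\epsilon_n(\mathsf H+1),\qquad\epsilon_n\to0.\tag{4.2}$$

### 4.2 Choice of the state

Let $\mathfrak F$ be the union of the algebras $\mathcal F(l,r)$. Let $\mathfrak F_0$ consist of the $x\in\mathfrak F$ for which $t\mapsto\tau_t(x)$ is norm differentiable. Time averaging shows that every local operator is a strong limit of elements of $\mathfrak F_0$ lying in a slightly larger local algebra.

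Consider the even states $\omega$ on $\mathfrak F$ such that

$$\omega(x^*bx)\le\omega(x^*[\mathsf H,x])\quad\text{for all }x\in\mathfrak F_0\text{ and all }b=b^*\in\mathfrak F\text{ with }b\le\mathsf H.\tag{4.3}$$

They form a weak-$*$ compact convex set. This set contains the limit points of the states given by homogeneous unit vectors $\Psi_n$ with $\mathsf H\Psi_n\to0$. Fix an extreme point $\omega$, with GNS space $\mathcal K$ and cyclic vector $\Omega$.

Taking $x=1$ in (4.3) and using (4.2), we see that $\omega$ is normal on each $\mathcal F(l,r)$. Taking $b=0$ and replacing $x$ by $1+cx$ with $c\in\mathbb C$, we get $\omega([\mathsf H,x])=0$. Thus $\omega$ is $\tau$-invariant, and $\tau$ is implemented by $e^{itH}$ with $H\Omega=0$.

The space $\mathfrak F_0\Omega$ is a core for $H$. So (4.3) says that *every inequality $b\le\mathsf H$ with local $b$ remains true on $\mathcal K$ with $H$ in place of $\mathsf H$.* This has three consequences.

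- $H\ge0$, so there are isometries $V_\pm:\mathcal H\to\mathcal K$ as in Sec. 2.
- Inequality (4.2) holds for $H$.
- By (3.3), $\|(e^{isQ}-1)\Omega\|\le C|s|$. Thus $\Omega$ lies in the domain of $Q$.

Let $p$ be an even projection commuting with $\mathfrak F$. The function

$$\langle p\Omega,e^{itH}x\Omega\rangle=\langle x^*\Omega,e^{-itH}p\Omega\rangle$$

extends boundedly and analytically to both half-planes, so it is constant. Hence $Hp\Omega=0$, and the functionals defined by $p\Omega$ and $(1-p)\Omega$ satisfy (4.3). By extremality, $p$ is $0$ or $1$. *The even commutant of $\mathfrak F$ is therefore trivial.*

### 4.3 Finite index

From now on all algebras act on $\mathcal K$. Let $\mathcal F(l,\infty)$ and $\mathcal F(-\infty,r)$ be generated by the local algebras in these half-lines. The vector $\Omega$ is cyclic for each of them. Indeed, every local $x$ can be translated into the half-line, and $\langle\xi,e^{itH}x\Omega\rangle$ cannot vanish on an interval without vanishing identically.

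Put $\mathcal F=\mathcal F(-1,\infty)$. By (4.1), Proposition B.2 and its mirror image give faithful normal conditional expectations

$$\mathcal F^\natural\to\mathcal A_-(-\infty,-1),\qquad\mathcal F(-\infty,1)^\natural\to\mathcal A_+(1,\infty).$$

They also show that the two target algebras are isomorphic to their Fock versions.

Write $\mathcal K=\mathcal K_0\otimes K$. Let $\mathcal B_-$ and $\mathcal B_+$ be the algebras on $\mathcal K_0$ generated by $\psi$ in $(-\infty,-1)$ and in $(-1,\infty)$. Conjugate the second expectation by the implementer of a compactly supported diffeomorphism sending $1$ to $-1$. We find that $\mathcal B_\pm$ are factors, that

$$\mathcal F=\mathcal B_+\otimes B(K)\cong\mathcal A(-1,\infty)\otimes B(K),$$

and that both inclusions $\mathcal B_-\subset\mathcal B_+^\natural$ and $\mathcal B_+\subset\mathcal B_-^\natural$ have faithful normal expectations.

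Up to conjugation by $Z$, the second inclusion is the commutant of the first. The relative commutant has trivial even part by Sec. 4.2, so its dimension is at most two. By Proposition B.3, the expectation $\mathcal F^\natural\to\mathcal A_-(-\infty,-1)$ has a finite index $d$.

We transfer this bound to $\mathcal F$. Let $S\in\mathcal F$ be the projection onto the closure of $\mathcal F'\Omega$. By the analyticity argument above, the closure of $\mathcal F(l,\infty)'\Omega$ does not depend on $l$. So $S$ belongs to every $\mathcal F(l,\infty)$. Being even, it commutes with $\psi_-$.

On $S\mathcal K$, the vector $\Omega$ is cyclic and separating for $S\mathcal FS$, whose graded commutant is $\mathcal F^\natural S\cong\mathcal F^\natural$. Write $z\mapsto[z]$ for the isomorphism of $\mathcal A(-1,\infty)$ onto $\mathcal A_-(-1,\infty)S$. The second part of Proposition B.2 gives

$$SxS\le d\,[V_-^*xV_-]\qquad\text{for }0\le x\in\mathcal F.\tag{4.4}$$

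We need one more estimate. For a polynomial $y$ in the fields, let $y^\lambda$ be obtained by replacing each test function $f$ by $f^\lambda$. Suppose that $y$ is a polynomial in $\psi_+$ supported in $(0,\infty)$. Choose $\lambda_0\ge1$ so that $y^\lambda$ is supported in $(1,\infty)$ for $\lambda\ge\lambda_0$. We claim that

$$\sup_{\lambda\ge\lambda_0}\|z_ny^\lambda\Omega\|\to0\quad\text{if }z_n\in\mathcal F\text{ is bounded and tends strongly to }0.\tag{4.5}$$

To see this, realize $\mathcal F$ on $\mathcal H\otimes K$. Since $\mathcal F$ is a type III factor, $\omega$ is a vector state there. Vectors $m'(\Omega_0\otimes k)$ with $m'\in\mathcal F'$ are total, so it suffices to treat $\Omega_0\otimes k$ in place of $\Omega$.

Approximate $y\Omega_0$ within $\epsilon$ by $y'\Omega_0$, with $y'\in\mathcal A(-1,\infty)'$. For $\lambda\ge1$, the operator $D_\lambda y'D_\lambda^*$ still commutes with $\mathcal F$. So for a unit vector $k$,

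$$\|z_ny^\lambda(\Omega_0\otimes k)\|\le\epsilon\|z_n\|+\|y'\|\,\|z_n(\Omega_0\otimes k)\|,$$

which proves (4.5). Altogether, we deduce

**Proposition 4.1.** *The rotor model has a locally normal ground state for which $\Omega\in D(Q)$ and (4.2), (4.4), (4.5) hold. The mirror statements, with left and right and with $+$ and $-$ interchanged, hold for the same state.*

## 5 Infrared limit

The numbers $\omega(x^\lambda)$, where $x$ is a polynomial in $\psi_+$ and $\psi_-$, are bounded and equicontinuous in the $L^2$ norms of the test functions. Hence they all converge along some sequence $\lambda\to\infty$, which we fix.

The limit is a translation invariant even state of positive energy. Its GNS construction gives a half-line theory, because the gap of length $2$ in Sec. 4.1 shrinks to zero. We mark its data by $\infty$ when needed. The operators

$$E_\lambda(x)=D_\lambda^*V_-^*x^\lambda V_-D_\lambda$$

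on $\mathcal H$ converge weakly to $E_\infty(x)=V_{-,\infty}^*\,x\,V_{-,\infty}$.

### 5.1 Locality of the expectations

Let $x$ be a monomial supported in $I=(l,r)$. By (4.1), $E_\lambda(x)\in\mathcal A(l,\infty)$ for large $\lambda$. We shall show that $E_\lambda(x)$ converges strongly and that its limit lies in $\mathcal A(I)$.

First, there is an even unitary $v\in\mathcal F(-3,2)$ such that

$$v^*\mathcal F(-L,1)v\subset\mathcal A_-(-L,-1)\qquad\text{for all }L\ge3 .$$

To construct it on $\mathcal H\otimes K$, begin with a diffeomorphism supported in $(-3,2)$ that sends $1$ to $-2$. Next, choose even isometries $v_k\in\mathcal A(-2,-1)$ and $v_k'\in\mathcal A(1,2)$, indexed by a basis of $K$, such that the ranges in each family are orthogonal and sum to $\mathcal H$. Conjugation by the unitary $\sum_{k,m}v_k'^*v_m\otimes|k\rangle\langle m|$ maps $\mathcal A(-L,-2)\otimes B(K)$ into $\mathcal A(-L,-1)\otimes1$. The product of these two unitaries is $v^*$.

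Choose $l<l'<r'<r$ so that $x^\lambda\in\mathcal F(\lambda l',\lambda r')$ for large $\lambda$. Translate $x^\lambda$ to an element $y\in\mathcal F(-L,1)$, and write $y=vy_0v^*$. The norms of $y$, $Hy\Omega$ and $Hy^*\Omega$ are bounded independently of $\lambda$.

By Kaplansky's theorem, $v$ is a $*$-strong limit of finite sums $\tilde v=\sum b_ic_i$ of norm at most $1$, with homogeneous $b_i\in\mathcal A_-(-3,-1)$ and $c_i\in\mathcal F(-1,2)$. We have

$$(y-\tilde vy_0\tilde v^*)\Omega=(v-\tilde v)v^*y\Omega+\tilde vy_0(v-\tilde v)^*\Omega .$$

By (4.2), this is small uniformly in $\lambda$. The same holds with $y^*$ in place of $y$. Fix such a $\tilde v$. Since $y_0$ graded-commutes with the $c_i$,

$$V_-^*\tilde vy_0\tilde v^*V_-=\sum_{i,j}\pm\,b_i\,y_0\,(V_-^*c_ic_j^*V_-)\,b_j^* .$$

The finitely many operators in parentheses lie in $\mathcal A(-1,\infty)$ and do not depend on $\lambda$. Approximate them $*$-strongly by local elements of that algebra with the same parity. Then translate back and rescale.

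We conclude that, for every $\epsilon>0$ and all large $\lambda$, there is $z_\lambda\in\mathcal A(I)$ with

$$\|z_\lambda\|\le C_\epsilon,\qquad\|(E_\lambda(x)-z_\lambda)\Omega_0\|+\|(E_\lambda(x)-z_\lambda)^*\Omega_0\|\le\epsilon.\tag{5.1}$$

The vectors $PE_\lambda(x)\Omega_0$ are bounded. So (5.1) and the second part of Proposition A.1 show that the vectors $E_\lambda(x)\Omega_0$ form a precompact set. They therefore converge in norm. Since $\Omega_0$ is separating for $\mathcal A(l,\infty)$, the convergence of $E_\lambda(x)$ is strong.

Put $e=E_\infty(x)$. Taking weak limit points in (5.1), we obtain $z_n\in\mathcal A(I)$ with $z_n\Omega_0\to e\Omega_0$ and $z_n^*\Omega_0\to e^*\Omega_0$. For $w\in\mathcal A(I)'$ and $w_1,w_2\in\mathcal A(l,\infty)'$,

$$\langle w_1\Omega_0,wew_2\Omega_0\rangle=\lim\langle w_1\Omega_0,ww_2z_n\Omega_0\rangle=\lim\langle w_1z_n^*\Omega_0,ww_2\Omega_0\rangle=\langle w_1\Omega_0,eww_2\Omega_0\rangle .$$

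Hence $e\in\mathcal A(I)$. Together with the mirror argument, this proves the first half of (B4).

### 5.2 The index in the limit

Let $y=\sum_iy_{-,i}\,y_{+,i}$, where $y_{\pm,i}$ are polynomials in $\psi_\pm$ supported in $(0,\infty)$. The vectors $y\Omega_\infty$ are dense by Proposition B.1. We first observe that

$$(1-S)y^\lambda\Omega\to0.\tag{5.2}$$

Indeed, $S$ commutes with $y_{-,i}^\lambda$. Let $S_n\in\mathcal F$ be a bounded sequence of even local operators converging strongly to $S$. For fixed $n$ and large $\lambda$,

$$(1-S)y_{+,i}^\lambda\Omega=(S_n-S)y_{+,i}^\lambda\Omega+y_{+,i}^\lambda(1-S_n)\Omega .$$

Both terms are small for large $n$, the first one by (4.5).

Now let $x$ be a polynomial supported in a bounded interval $I$. By translation we may assume $I\subset(0,\infty)$. Inequality (4.4) gives

$$\|x^\lambda Sy^\lambda\Omega\|^2\le d\,\big\langle y^\lambda\Omega,[D_\lambda E_\lambda(x^*x)D_\lambda^*]\,y^\lambda\Omega\big\rangle.\tag{5.3}$$

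Choose a bounded sequence of polynomials $p_m$ in $\psi$, supported in $I$, that converges strongly to $E_\infty(x^*x)$. By Sec. 5.1, the operators

$$\big[D_\lambda\big(E_\lambda(x^*x)-p_m\big)\,y_{-,i}\,D_\lambda^*\big]\in S\mathcal FS$$

tend to $0$ on $\Omega$ as $\lambda,m\to\infty$. They therefore tend strongly to $0$.

By (4.5), we may replace $E_\lambda(x^*x)$ by $p_m$ in (5.3) with a vanishing error. By (5.2), we may then drop $S$. Letting $\lambda\to\infty$ and then $m\to\infty$, we obtain

$$x^*x\le d\,E_-(x^*x)$$

in the limit theory. Kaplansky's theorem extends this to $\mathcal M(I)$. The mirror argument treats $E_+$, and (B4) follows.

### 5.3 Simple components

In this subsection all objects belong to the limit theory. By (B4) and Takesaki's theorem [20], the modular group of $\mathcal M(I)$ restricts to that of $\mathcal A_\pm(I)$. It thus acts on both fields by the Möbius flow of $I$.

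For $I=(0,r)$ with $r\to\infty$, these flows converge on test functions to the dilations. Invariance and the KMS condition pass to the limit. Together with translation invariance, this shows that the state is dilation invariant. Moreover, $\Omega$ is separating for $\mathcal M=\mathcal M(0,\infty)$ [21, Cor. 5.3.9], and the modular group of $\mathcal M$ consists of the dilations. The expectation $E_-$ and its bound extend to $\mathcal M$.

Put $\mathcal Z=\bigcap_t\mathcal M(t,\infty)$. Its elements graded-commute with $\psi_-$, so $E_-$ is scalar on $\mathcal Z$. Every nonzero projection $p\in\mathcal Z$ therefore has $\omega(p)\ge1/d$. Hence $\mathcal Z$ is finite-dimensional.

The dilations preserve $\mathcal Z$. By recurrence, there are dilations with factors tending to $0$ that converge to the identity on $\mathcal Z$. Approximate $z\in\mathcal Z$ by elements of $\mathcal M(0,r)$ of no larger norm, and apply these dilations. We find that $z\in\mathcal M(0,\delta)$ for every $\delta>0$.

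It follows that $z$ also graded-commutes with $\psi_+$ in $(0,\infty)$, and hence with $\mathcal M$. An odd $z$ would satisfy $zz^*=-z^*z$ and would vanish. So $\mathcal Z$ is even and abelian. The translations act on it continuously, hence trivially. Consequently $\mathcal Z$ lies in every $\mathcal M(I)$ and commutes with all fields.

For $x\in\mathcal M$, the weak limit points of $T^{-1}\int_T^{2T}\tau_t(x)\,dt$ lie in $\mathcal Z$. The mean ergodic theorem then gives $\ker H=\mathcal Z\Omega$.

Restrict the theory to $p\mathcal K$, where $p$ is a minimal projection of $\mathcal Z$. The new vacuum is $\omega(p)^{-1/2}p\Omega$, and the new isometries are $\omega(p)^{-1/2}pV_\pm$. Condition (B5) now holds. Condition (B4) persists, since $p\in\mathcal M(I)$.

A central element of $\mathcal Mp$ is fixed by the dilations, so it maps the vacuum into $\ker H$. It is therefore a scalar. Finally, by Takesaki's theorem again, $W$ commutes with the modular groups of all bounded intervals, and these generate the Möbius group. We have proved

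**Proposition 5.1.** *The infrared limit is a finite direct sum of dilation covariant half-line theories satisfying (B4) and (B5). In each of them $\mathcal M(0,\infty)$ is a factor with separating vector $\Omega$, and $W$ commutes with the Möbius group.*

## 6 Gluing of currents and stress tensor

### 6.1 Currents

Return for a moment to the ground state of Sec. 4. Apply (3.5) to $\Omega$ and differentiate at $s=0$:

$$(e^{iH}-1)Q\Omega=V_+J(g_+\iota_+X)\Omega_0+V_-J(g_-\iota_-X)\Omega_0 .$$

Apply $\int f(t/\lambda)e^{itH}dt$ to both sides, with $f\in C_c^\infty(\mathbb R)$. On the left, $Q\Omega$ is multiplied by the function

$$E\mapsto\lambda(e^{iE}-1)\int f(t)e^{it\lambda E}dt$$

of $H$. This function is bounded uniformly in $\lambda$ and tends pointwise to $0$. So the left side tends to $0$.

On the right, the test functions become $f(\cdot/\lambda)*g_\pm$. After rescaling, they converge to $\pm f$ in $C_c^\infty$. Thus

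$$\big\|V_+D_\lambda J(f\iota_+X)\Omega_0-V_-D_\lambda J(f\iota_-X)\Omega_0\big\|\to0 .$$

The operators $D_\lambda^*V_-^*V_+D_\lambda$ converge weakly to the operator $W$ of the limit theory. Expanding the square of the norm, we obtain

$$V_+J(f\iota_+X)\Omega_0=V_-J(f\iota_-X)\Omega_0$$

in the limit theory, and hence in each of its components. Proposition C.2 now gives (B6).

### 6.2 Stress tensor

Fix a component from Proposition 5.1. We first show that the outgoing fermions carry all the energy.

The inclusion $\mathcal N=\mathcal A_-(0,\infty)\subset\mathcal M(0,\infty)$ has finite index. Let $\mathcal J$ be the modular conjugation of $\mathcal M(0,\infty)$. By Proposition B.2, $\mathcal A_-(-\infty,0)^\natural=\mathcal J\mathcal N'\mathcal J$. The even operators commuting with all $\psi_-$ thus lie in $\mathcal N'\cap\mathcal J\mathcal N'\mathcal J$. By Proposition B.3, they form a finite-dimensional algebra.

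For $\epsilon>0$, the outgoing modes with $p>\epsilon$ act by a multiple of their Fock representation. Indeed, consider the subspace they generate from their common vacua. Its orthogonal complement is invariant under these modes and under $e^{itH}$. If the complement were nonzero, a vector in it with energy within $\epsilon$ of the minimum would be such a vacuum, a contradiction.

Let $P_\epsilon$ be the energy of these modes. The operators $P_\epsilon$ commute with each other and with $H$. The difference $H-P_\epsilon$ commutes with the modes above $\epsilon$ and equals $H$ on their vacua, so it is nonnegative. As $\epsilon\to0$, it decreases to an operator $H_0\ge0$ such that $e^{itH_0}$ is even and commutes with all $\psi_-$.

By the preceding paragraphs, $H_0$ has finite spectrum. By dilation covariance, this spectrum is invariant under scaling. Therefore $H_0=0$, that is,

$$H=\sup_\epsilon P_\epsilon.\tag{6.1}$$

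The $O(N)$-invariant two-particle vectors in $\mathcal H$ carry the sum of the irreducible Möbius representations of lowest weights $2,4,6,\dots$, each occurring once. The first of them is spanned by the vectors $T(f)\Omega_0$. By Schur's lemma, there is a constant $\kappa$ such that

$$\langle T(f)\Omega_0,W\eta\rangle=\kappa\,\langle T(f)\Omega_0,\eta\rangle\tag{6.2}$$

for all $O(N)$-invariant $\eta$ with at most two particles.

Let $f$ be real, and put $\xi_j=\psi^j(g)\Omega_0$ and $\xi_j'=\psi^j(g')\Omega_0$. Suppose that $g$ and $g'$ are supported to the right of $f$. By (B2) and Proposition C.1, we may move $T_-(f)$ past the incoming fields. Applying (6.2) to $\eta=\sum_j\psi^j(g')^*\psi^j(g)\Omega_0$ gives

$$\sum_j\langle V_+\xi_j',T_-(f)V_+\xi_j\rangle=\kappa\sum_j\langle\xi_j',T(f)\xi_j\rangle.\tag{6.3}$$

When $g$ and $g'$ are translated, both sides are boundary values of analytic functions of the two translation parameters. So (6.3) holds for all compactly supported $f,g,g'$. By Proposition C.1, it extends to Schwartz functions $f$.

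Take $g'=g\ne0$ and let $f$ tend to $1$ as in Proposition C.3. By (6.1), the left side of (6.3) tends to

$$\sum_j\langle V_+\xi_j,HV_+\xi_j\rangle=\sum_j\langle\xi_j,P\xi_j\rangle>0 .$$

The right side tends to $\kappa$ times the same number. Hence $\kappa=1$.

Since $V_\pm$ are isometries, (6.2) now implies $V_+T(f)\Omega_0=V_-T(f)\Omega_0$. Proposition C.2 gives (B3). Together with the necessity of (1.1) shown in Sec. 2, this proves

**Theorem 6.1.** *Let $G$ be a compact connected Lie group and let $\iota_\pm:G\to SO(N)$ be homomorphisms. A $G$-symmetric simple conformal boundary condition of finite index for $N$ free Majorana fermions exists if and only if the anomaly cancellation condition (1.1) holds.*

**Remark.** All correlation functions of this boundary condition are $G$-invariant. Indeed, if $f=1$ on the support of a polynomial $x$, then (B6) shows that the commutator with $J_+(f\iota_+X)$ generates the action of $X$ on both fields in $x$. Replace $f$ by $f(\cdot/\mu)$. The vector $J_+(f(\cdot/\mu)\,\iota_+X)\Omega$ tends weakly to $0$ as $\mu\to\infty$, so the expectation of the commutator vanishes.

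**Example 1: the 1-5-7-8-9 model.** Here $G=SU(2)\times U(1)$. The incoming complex fermions form $SU(2)$ multiplets of dimensions $1,5,9$ and the outgoing ones form multiplets of dimensions $7,8$. The $U(1)$ charge of each multiplet equals its dimension, up to sign. Since

$$1+5+9=7+8,\qquad1^3+5^3+9^3=7^3+8^3,$$

we have $N=30$ and (1.1) holds. A symmetric boundary condition exists, independently of the conjecture used in [9].

**Example 2: chiral abelian gauge theories.** Consider nonzero integer charges with $\sum q_i=\sum q_i^3=0$ and a monopole of charge $m>0$. The lowest partial waves form multiplets of dimensions $n_i=m|q_i|$, incoming or outgoing according to the sign of $q_i$ [5]. The sums of $n_i$, of $n_i(n_i^2-1)$ and of $n_iq_i^2$ agree on the two sides. So in every such theory there is a boundary condition preserving both the rotations and the electric charge.

## 7 Conclusions

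We have shown that the equality of levels is the only obstruction to a symmetric simple conformal boundary condition for free fermions with a compact connected symmetry group. Beyond making the two current algebras agree, the equality was used to define a rotor that conserves the charges. The rest of the argument relied on the locality of that model and on the positivity of its energy.

The result is an existence theorem for the theory on the half-plane. The infrared limit is taken along a subsequence, and we obtain neither a closed formula for $W$ nor the value of the index. We have not studied annulus amplitudes, and we make no claim that the boundary condition is rational.

# Appendices

## A Local compactness

The next statement is a phase-space property of the kind introduced in [22].

**Proposition A.1.** *Let $I$ be bounded and let $R\ge0$ have compact resolvent on $K$. The restrictions to $\mathcal A(I)\otimes B(K)$ of the vector states $\varphi$ with $\varphi(P+R)\le E$ form a norm-precompact set. Moreover, the map $z\mapsto1_{[0,E]}(P)z\Omega_0$ is compact on $\mathcal A(I)$.*

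*Proof.* Choose $\vartheta\in C_c^\infty(\mathbb R)$ equal to $\pi/2$ on $I$. Add a second copy $\tilde\psi$ of the fermions, in its vacuum state. The rotation by the angle $\vartheta(u)$ between the two copies is implementable by (F2). So the substitution

$$\psi(f)\mapsto\psi(\sin\vartheta\,f)+\tilde\psi(\cos\vartheta\,f)$$

turns $\varphi$ into a normal state $\tilde\varphi$ on $B(\mathcal H\otimes K)$. It agrees with $\varphi$ on $\mathcal A(I)\otimes B(K)$.

Let $\Pi$ project onto the test functions $f$ with $\psi(f)\Omega_0=0$. Let $\Pi_M\le\Pi$ project onto those of energy above $M$. The operators $(1-\Pi_M)\sin\vartheta\,\Pi$ and $(1-\Pi)\cos\vartheta\,\Pi$ are Hilbert–Schmidt, as their Fourier kernels show. For an orthonormal basis $e_j$ of the range of $\Pi$,

$$\sum_{j>m}\tilde\varphi\big(\psi(e_j)^*\psi(e_j)\big)\le\frac{2E}M+2\sum_{j>m}\|(1-\Pi_M)\sin\vartheta\,e_j\|^2+\sum_{j>m}\|(1-\Pi)\cos\vartheta\,e_j\|^2 .$$

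Choosing first $M$ and then $m$ makes the right side small, uniformly in $\varphi$. Thus the states $\tilde\varphi$ are concentrated, up to a uniformly small error, on the Fock space of $m$ modes tensored with a spectral subspace of $R$. This space is finite-dimensional, which proves the first assertion.

By polarization, the functionals $z\mapsto\langle\eta,z\Omega_0\rangle$, with $\|\eta\|\le1$ and $\eta$ of energy at most $E$, form a precompact set. Schauder's theorem gives the second assertion. ∎

## B Operator-algebraic facts

**Proposition B.1.** *In a half-line theory, fix two open intervals $I_\pm$. The vectors $y_-y_+\Omega$, where $y_\pm$ is a polynomial in $\psi_\pm$ supported in $I_\pm$, span a core for every power of $H$. The vector $\Omega$ is cyclic and separating for $\mathcal M(I)$ when $I$ is bounded.*

*Proof.* We use the Reeh–Schlieder argument. Let $\ell$ be a functional that is continuous in the graph norm of $H^k$ and vanishes on these vectors. Evaluate it on a monomial vector whose factors are translated by $t_1,\dots,t_n$. The result is the boundary value of a function analytic in $t_1,\ t_2-t_1,\ \dots,\ t_n-t_{n-1}$ in the upper half-plane.

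So, for a fixed order of the signs, vanishing for one choice of supporting intervals implies vanishing for all choices. Placing the outgoing fields to the left of the incoming ones, we may reorder the factors by (B2). Hence $\ell$ vanishes on all monomial vectors. These span a dense translation invariant subspace of $\mathcal D$, which is a core. Thus $\ell=0$.

Taking $I_\pm=I$ gives cyclicity. Taking $I_-$ to the left and $I_+$ to the right of $I$ shows that $\Omega$ is cyclic for $\mathcal M(I)^\natural$, hence separating for $\mathcal M(I)$. ∎

**Proposition B.2.** *Consider a representation of the fermions by odd operators in which an even vector $\Omega$ induces the vacuum state. Let $V$ be the corresponding isometry and $\mathcal B(I)$ the generated algebras. Let $\mathcal M$ be a graded von Neumann algebra with cyclic vector $\Omega$, such that $\mathcal B(l,\infty)\subset\mathcal M$ and $\mathcal B(-\infty,l)\subset\mathcal M^\natural$.*

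1. *The map $x\mapsto V^*xV$ defines a faithful normal conditional expectation $\mathcal M^\natural\to\mathcal B(-\infty,l)\cong\mathcal A(-\infty,l)$.*
2. *If $\Omega$ is also separating, the same formula gives an expectation $\mathcal M\to\mathcal B(l,\infty)$. If $\mathcal J$ is the modular conjugation of $\mathcal M$, then $\operatorname{Ad}(Z\mathcal J)$ carries the latter inclusion, with its expectation, onto the former.*

*Proof.* For $x\in\mathcal M^\natural$, the operator $V^*xV$ graded-commutes with $\mathcal A(l,\infty)$. So it lies in $\mathcal A(-\infty,l)$ by (F1). The vector $\Omega$ is separating for $\mathcal M^\natural$. This gives both the isomorphism $\mathcal B(-\infty,l)\cong\mathcal A(-\infty,l)$ and the faithfulness.

In the second case, the same argument applies to $\mathcal M$. Takesaki's theorem [20] gives $\mathcal JV=V\mathcal J_0$, where $\mathcal J_0$ is the modular conjugation of $\mathcal A(l,\infty)$. For $b\in\mathcal B(l,\infty)$, the operator $Z\mathcal Jb\mathcal JZ^*\in\mathcal M^\natural$ therefore agrees on $\Omega$ with the corresponding element of $\mathcal B(-\infty,l)$. Since $\Omega$ is separating, the two operators coincide. The expectations correspond because a state-preserving expectation is unique. ∎

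**Proposition B.3.** *Let $\mathcal N\subset\mathcal M$ be type III factors with a faithful normal conditional expectation $E$.*

1. *Suppose that $\mathcal N'\cap\mathcal M$ is finite-dimensional and that there is a faithful normal expectation $\mathcal N'\to\mathcal M'$. Then $E$ has finite index.*
2. *The index of $E$ is the least $d$ such that $x\le d\,E(x)$ for all $x\ge0$. If it is finite, then $\mathcal N'\cap\mathcal J\mathcal N'\mathcal J$ is finite-dimensional, where $\mathcal J$ is the modular conjugation of $\mathcal M$ in its standard form.*

*Proof.* The index is $E^{-1}(1)$, where $E^{-1}$ is the dual operator-valued weight from $\mathcal N'$ to $\mathcal M'$ [23]. Haagerup proved that, if an inclusion has a faithful normal expectation, then each of its faithful normal semifinite operator-valued weights is semifinite on the relative commutant [24, Thm. 6.6]. Apply this to $\mathcal M'\subset\mathcal N'$. A semifinite weight on a finite-dimensional algebra is finite, so $E^{-1}(1)<\infty$.

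The first statement in part 2 is the Pimsner–Popa characterization of the index [25, 26]. For the second, $\mathcal J\mathcal N'\mathcal J$ is the Jones extension of $\mathcal N\subset\mathcal M$. It contains $\mathcal N$ with finite index, and inclusions of finite index have finite-dimensional relative commutants [23]. ∎

## C Wick bilinears

Here we work in a half-line theory, and $B$ and $B'$ denote either $T$ or a current $f\mapsto J(fX)$.

**Proposition C.1.** *The forms $B_\pm(f)$ are well defined on $\mathcal D$ and satisfy*

$$|\langle\xi,B_\pm(f)\xi'\rangle|\le C\|f\|_1\,\|(1+H)^3\xi\|\,\|(1+H)^3\xi'\| .$$

*For $f\in C_c^\infty(I)$, they are limits on $\mathcal D$ of even operators $B_\pm^\eta\in\mathcal A_\pm(I)$ such that $B_\pm^\eta\Omega\to V_\pm B(f)\Omega_0$ in norm.*

*Proof.* On vectors of energy at most $E$, only the modes $p\le E$ contribute to the annihilation part of $\psi_\pm(u)$. That part and its derivative thus have norms at most $CE^{1/2}$ and $CE^{3/2}$ there, and they do not raise the energy. Between vectors of energies at most $E$ and $E'$, each Wick monomial is bounded by $C(1+E)^2(1+E')^2$. Summing over dyadic energy shells gives the estimate.

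To obtain $B_\pm^\eta$, convolve both fields with a mollifier of width $\eta$. This multiplies the modes by uniformly bounded functions that tend to $1$ locally uniformly. The forms converge by the same estimate. The two-particle vacuum vectors converge by dominated convergence. ∎

**Proposition C.2.** *If $V_+B(f)\Omega_0=V_-B'(f)\Omega_0$ with $f\in C_c^\infty(I)$, then $B_+(f)=B'_-(f)$.*

*Proof.* Take $y_-$ supported to the left of $I$ and $y_+$ supported to the right. By (B2), the operator $B_+^\eta-B_-'^{\,\eta}$ commutes with $y_-y_+$. It also tends to $0$ on $\Omega$. So the two forms agree when their second argument is $y_-y_+\Omega$. Propositions B.1 and C.1 extend the equality to $\mathcal D$. ∎

**Proposition C.3.** *Let $f$ be a real Schwartz function with $f(0)=1$ whose Fourier transform is supported in $[-1,1]$. For $\xi\in\mathcal D$, and with $P_\epsilon$ as in Sec. 6.2,*

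$$\lim_{\mu\to\infty}\langle\xi,T_-(f(\cdot/\mu))\xi\rangle=\sup_\epsilon\langle\xi,P_\epsilon\xi\rangle .$$

*Proof.* Normalize the Fourier transform so that $\int\hat f=1$. The terms of $T_-(f(\cdot/\mu))$ with two creators or two annihilators involve only momenta at most $1/\mu$. The remaining term has the kernel

$$\mu\,\hat f\big(\mu(p-p')\big)\,\frac{p+p'}2,$$

supported in $|p-p'|\le1/\mu$.

Collect all contributions in which some momentum is at most $2/\mu$. All their momenta are then at most $3/\mu$. After scaling, their kernels are $1/\mu$ times fixed smooth kernels on finitely many rectangles. These are of trace class. A fermion bilinear is bounded by a constant times the trace norm of its kernel, so these contributions are $O(1/\mu)$.

Let $n$ be the one-particle density matrix of $\xi$ for the outgoing modes. The positive operator $p^{1/2}np^{1/2}$ has trace $\sup_\epsilon\langle\xi,P_\epsilon\xi\rangle\le\langle\xi,H\xi\rangle$. The remaining contribution is $\operatorname{Tr}(K_\mu\,p^{1/2}np^{1/2})$, where $K_\mu$ has the kernel

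$$\mu\,\hat f\big(\mu(p-p')\big)\,\frac{p+p'}{2\sqrt{pp'}}\;1_{\{p,\,p'>2/\mu\}} .$$

On its support $2/3\le p/p'\le3/2$. By Schur's test, the operators $K_\mu$ are uniformly bounded. They converge strongly to $1$, and the assertion follows. ∎
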